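\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Ho}{\mathcal{H}_{-1}(n)}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\comod}{\text{-}\mathrm{comod}}
\newcommand{\mf}{\mathfrak}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}

\title{Real Springer varieties and quantum $GL_m$ at $q=-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

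\begin{document}

\begin{abstract}
We determine the equivariant derived categories of the real nilpotent cone of type $A$ and of the real affine Grassmannian of $GL_m(\R)$, with coefficients in any field of characteristic different from two. Perverse sheaves on the real affine Grassmannian form the monoidal category of representations of the fiber product of two copies of quantum $GL_m$ at $q=-1$ over their Frobenius quotient. The equivariant derived category is the derived category of these representations. As a consequence we obtain an explicit complex of modules over the Hecke algebra at $q=-1$ that computes the cohomology of every real Springer variety. The top cohomology is the corresponding Specht module.
\end{abstract}

\maketitle

\section{Introduction}

Fix a partition $\lambda$ of $n$ and a real nilpotent matrix $x_\lambda$ of Jordan type $\lambda$. The real Springer variety
\[
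X^\lambda_\R=\{\,0=U_0\subset U_1\subset\dots\subset U_n=\R^n \mid \dim U_i=i,\ x_\lambda U_i\subseteq U_{i-1}\,\}
\]
is a compact space of dimension $d_\lambda=\sum_i(i-1)\lambda_i$. Over the complex numbers, the topology of Springer varieties is governed by representation theory on three levels.
\begin{enumerate}
\item The symmetric group acts on their cohomology, and the top degree is a Specht module.
\item Equivariant perverse sheaves on the nilpotent cone are modules over the Schur algebra \cite{Mau}.
\item Spherical perverse sheaves on the affine Grassmannian are representations of $GL_m$ \cite{MV}.
\end{enumerate}

Motivated by odd Khovanov homology \cite{ORS}, Lauda and Russell \cite{LR} proposed an odd counterpart of the first level. They replace polynomials by skew polynomials, and the symmetric group by the Hecke algebra $\Ho$. This algebra is generated by $T_1,\dots,T_{n-1}$ subject to the braid relations and $(T_i-1)^2=0$. They left open what geometry lies behind the construction. For partitions with two rows, Eberhardt, Naisse and Wilbert \cite{ENW}, building on \cite{NV}, showed that the odd cohomology is the cohomology ring of $X^\lambda_\R$. That identification cannot extend to three rows, since already the real flag manifold has the wrong Betti numbers.

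In this article we find the real form of all three levels, for every Jordan type. Throughout, $\kk$ is a field of characteristic different from two.

Let $O$ be the bialgebra of quantum $m\times m$ matrices of Dipper and Donkin \cite{DD} at $q=-1$. It is generated by the $x_{ia}$ for $1\le i,a\le m$, with $\Delta(x_{ia})=\sum_j x_{ij}\otimes x_{ja}$. Its relations, for $i<j$ and $a<b$, are
\begin{equation}\label{eq-O}
\begin{aligned}
x_{ja}x_{ia}&=x_{ia}x_{ja}, & x_{ib}x_{ia}&=-x_{ia}x_{ib},\\
x_{ja}x_{ib}&=-x_{ib}x_{ja}, & x_{jb}x_{ia}&=x_{ia}x_{jb}+2x_{ib}x_{ja}.
\end{aligned}
\end{equation}
This bialgebra coacts on the ring of skew polynomials in $m$ variables. Up to a cocycle twist, it is the standard quantum matrix bialgebra at a primitive fourth root of unity \cite{DPW}. The squares $x_{ia}^2$ generate a central subbialgebra $Z$, the image of the quantum Frobenius map. Set
\[
A=O\otimes_Z O,\qquad z=\det(x_{ia}^2)\in Z .
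\]
Thus $A$ is generated by two commuting quantum matrices $(x_{ia})$ and $(y_{ia})$ with $x_{ia}^2=y_{ia}^2$. The localization $A[z^{-1}]$ is the coordinate algebra of the fiber product of two copies of quantum $GL_m$ over the ordinary group $GL_m$.

Write $N_n^{\le m}$ for the space of real nilpotent $n\times n$ matrices with at most $m$ Jordan blocks, and $\Gr$ for the real affine Grassmannian of $GL_m(\R)$. All comodules are finite dimensional.

\begin{thmm}\hfill
\begin{enumerate}
\item There is an equivalence of monoidal categories
\[
\bigoplus_{n\ge 0}\Perv_{GL_n(\R)}(N_n^{\le m},\kk)\simeq A\comod .
\]
\item There is an equivalence of monoidal categories
\[
\Perv_{GL_m(\R[[t]])}(\Gr,\kk)\simeq A[z^{-1}]\comod .
\]
\item In both cases the bounded equivariant constructible derived category is equivalent to the bounded derived category of comodules.
\end{enumerate}
\end{thmm}

Because the equivalence holds for derived categories, it determines all the cohomology of real Springer varieties. Take $m\ge n$. Let $\mf S$ be the finite dimensional algebra dual to the degree $n$ part of $A$, and let $e_\nu\in\mf S$ be the projection onto the weight $\nu\in\N^m$. Let $E=\kk^m$ be the natural comodule of the first copy of $O$. The tensor power $M=E^{\otimes n}$ carries commuting actions of $\mf S$ and $\Ho$. Let $e$ be the sum of the $e_\nu$ over those $\nu$ whose decreasing rearrangement is not dominated by $\lambda$.

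\begin{thmm}
The Hecke algebra $\Ho$ acts on $H^*(X^\lambda_\R,\kk)$. For every $i$, the module $H^{d_\lambda-i}(X^\lambda_\R,\kk)$ is the $i$th homology of the bar complex
\[
\cdots\to e_\lambda\mf S e\otimes e\mf S e\otimes eM\to e_\lambda\mf S e\otimes eM\to e_\lambda M .
\]
In particular, the top cohomology is the Specht module $S^\lambda_{-1}$.
\end{thmm}

Several earlier results describe parts of this picture. Nadler \cite{Na} proved a Satake equivalence for every real group, but for a subcategory of perverse sheaves, the one generated by specialization from the complex Grassmannian. Macerato and Taylor \cite{MT} studied the whole category for $PGL_2(\R)$. They identified the odd component with the principal block of quantum $SL_2$ at a fourth root of unity. A derived Satake equivalence for the quaternionic form of $GL$ is proved in \cite{CMNO}.

On the nilpotent cone, Chen and Nadler \cite{CN} used Grinberg's work \cite{Gri} to identify the endomorphism algebra of the real Springer sheaf over $\mathbb C$ with the Hecke algebra at $q=-1$. So the Hecke action in the second theorem is known in characteristic zero. Chen, Vilonen and Xue \cite{CVX} classified the simple objects in the corresponding setting of symmetric matrices. Hone \cite{Ho} compares real and complex flag varieties with coefficients modulo two. As far as we know, neither the full Satake category of a split real group of higher rank nor the cohomology of a general real Springer variety had been described algebraically.

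We use weight functors and fusion as in Mirkovi\'c and Vilonen \cite{MV}, and hyperbolic localization as in Braden \cite{Br}. Like Mautner \cite{Mau}, we pass between nilpotent matrices and lattices by a construction going back to Lusztig \cite{Lu}. Two features are special to the real case. Two points of the real line can collide from either side, and comparing the two limits produces the Hecke operator. The real regular orbit carries two equivariant local systems. These give the two copies of $O$, and they are glued because the sign local system has trivial square. We do not treat characteristic two or other Lie types.

\section{Sheaves on the real nilpotent cone}

\subsection{Conventions}

Sheaves are bounded semialgebraically constructible complexes of $\kk$-vector spaces, and all functors are derived. We write $D(X/G)$ for the equivariant derived category \cite{BL}. Put $G_n=GL_n(\R)$ and $\mf g_n=\End(\R^n)$, and let $N_n\subset\mf g_n$ be the nilpotent cone. We regard $\mf g_n/G_n$ as the stack of $n$-dimensional $\R[t]$-modules.

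The orbit $\mathcal O_\lambda\subset N_n$ of Jordan type $\lambda$ has codimension $2d_\lambda$, and the closure order is the dominance order $\unlhd$. Let $i_\lambda$ be the inclusion of $\mathcal O_\lambda$. We call $F\in D(N_n/G_n)$ \emph{perverse} if, for all $\lambda$, the complex $i_\lambda^*F$ lies in degrees $\le d_\lambda$ and $i_\lambda^!F$ lies in degrees $\ge d_\lambda$. This is the middle perversity, shifted so that a perverse sheaf lies in degree zero on the regular orbit. On a product of nilpotent cones the bounds are added.

\subsection{Induction and restriction}

Let $\nu=(\nu_1,\dots,\nu_r)$ be a sequence of nonnegative integers with sum $n$. Let $P=LU$ be the corresponding block upper triangular subgroup of $G_n$, with Lie algebra $\mf p=\mf l\oplus\mf u_\nu$. The diagram
\[
\mf l/L\xleftarrow{\ q\ }\mf p/P\xrightarrow{\ p\ }\mf g_n/G_n
\]
defines $\Ind_\nu=p_*q^*$. We write $F*F'=\Ind(F\boxtimes F')$, where $F$ is placed on the submodule and $F'$ on the quotient. This is a monoidal product.

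The group $U$ is contractible. So $\Ind_\nu$ has a left adjoint $\Res_\nu$ and a right adjoint $\Res'_\nu$, given by
\begin{equation}\label{eq-res}
\Res_\nu F=q_!\,i^*F\otimes\mathrm{or}(\mf u_\nu)[\dim\mf u_\nu],\qquad
\Res'_\nu F=q_*\,i^!F\otimes\mathrm{or}(\mf g_n/\mf p)[\dim\mf u_\nu].
\end{equation}
Here $i\colon\mf p\to\mf g_n$ is the inclusion, $q\colon\mf p\to\mf l$ is the projection, and $\mathrm{or}$ denotes the orientation character. All three functors are transitive and preserve nilpotent support. They also make sense after taking the product with a parameter space.

\begin{lem}\label{lem-ind}
The functor $\Ind_\nu$ is $t$-exact on sheaves with nilpotent support.
\end{lem}

\begin{proof}
We may assume $r=2$. Consider the $x_\lambda$-stable subspaces on which $x_\lambda$ has type $\alpha$, with quotient of type $\beta$. They form a variety of dimension at most $d_\lambda-d_\alpha-d_\beta$, by the bound on the degree of Hall polynomials \cite[II.4.3]{Mac}. The real points satisfy the same bound. Hence $\Ind_\nu$ is right $t$-exact.

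The map $p$ is proper. We also have $q^!=q^*$, because the contributions of $\mf u_\nu$ and $U$ to the relative dualizing complex cancel. So $\Ind_\nu$ commutes with Verdier duality and is left $t$-exact as well.
\end{proof}

The next lemma is Braden's theorem \cite{Br} for a linear action of $\R_{>0}$. We include a proof for the real setting.

\begin{lem}\label{lem-braden}
Let $Y$ be a locally compact semialgebraic set and $V_\pm$ real vector spaces. Let $s\in\R_{>0}$ act on $V=Y\times V_+\times V_-$ by $(y,sv_+,s^{-1}v_-)$. Write $i_\pm\colon Y\times V_\pm\to V$ for the inclusions and $\pi_\pm\colon Y\times V_\pm\to Y$ for the projections. For equivariant $F$ there is a natural isomorphism $\pi_{-*}i_-^!F\cong\pi_{+!}i_+^*F$.
\end{lem}

\begin{proof}
Let $j$ be the inclusion of $\{v_+\ne0\}$, and apply $\pi_{+!}i_+^*$ to the triangle
\[
i_{-*}i_-^!F\to F\to j_*j^*F\to .
\]
The first term becomes the restriction of $i_-^!F$ to $Y$. This equals $\pi_{-*}i_-^!F$, since $i_-^!F$ is conic \cite[Proposition 3.7.5]{KS}. It remains to show that the third term becomes zero.

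Write $v_+=r\theta$ with $\theta$ in the unit sphere $S$. Pass to the blow-up $\widetilde V=Y\times S\times[0,\infty)\times V_-$, which is proper over $V$, and let $\tilde\jmath$ be the inclusion of $\{r>0\}$. By equivariance, $j^*F$ is the pullback of a sheaf $F_0$ along
\[
g(y,\theta,r,v_-)=(y,\theta,rv_-).
\]
Let $B_\epsilon\subset V_-$ be the open ball of radius $\epsilon$. For open $\Omega\subset Y\times S$, the map $g$ is a submersion from $\Omega\times(0,\epsilon)\times B_\epsilon$ onto $\Omega\times B_{\epsilon^2}$ whose fibers are intervals. It therefore induces an isomorphism on cohomology with coefficients in $F_0$.

It follows that $g^*F_0\to\tilde\jmath_*j^*F$ is an isomorphism along $\{v_-=0\}$. On that locus $g^*F_0$ is pulled back from $Y\times S$. Since $H^*_c([0,\infty))=0$, its direct image with compact support to $Y$ vanishes.
\end{proof}

\begin{cor}\label{cor-res}
Let $\bar\nu$ be the reverse of $\nu$. Then $\Res_\nu\cong\Res'_{\bar\nu}$ after reversing the order of the factors, also in the presence of a parameter space. On sheaves with nilpotent support, $\Res_\nu$ is $t$-exact.
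\end{cor}

\begin{proof}
By transitivity assume $r=2$. Apply Lemma~\ref{lem-braden} to conjugation by $\mathrm{diag}(s\cdot 1_{\nu_1},1_{\nu_2})$ and compare with \eqref{eq-res}. By Lemma~\ref{lem-ind} and adjunction, $\Res$ is right $t$-exact and $\Res'$ is left $t$-exact.
\end{proof}

\subsection{Weight functors}

For $F\in D(N_n/G_n)$, let $\omega(F)$ be the stalk of $F$ at the module $\R[t]/(t^n)$. For $n>0$ the automorphism group of this module is the product of $\{\pm1\}$ with a contractible group, so $\Z/2$ acts on $\omega(F)$.

The module $\R[t]/(t^{a+b})$ has a unique submodule of dimension $a$. We use $t^b$ as the generator of this submodule and $1$ as the generator of the quotient. This gives associative isomorphisms
\begin{equation}\label{eq-omega}
\omega(F*F')\cong\omega(F)\otimes\omega(F').
\end{equation}

For $\nu\in\N^m$ with sum $n$, let $x_\nu\in\mf l$ have a single Jordan block in each factor. Define $W_\nu F$ to be the stalk of $\Res_\nu F$ at $x_\nu$. Up to an orientation character,
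\begin{equation}\label{eq-W}
W_\nu F=R\Gamma_c(x_\nu+\mf u_\nu,F)[\dim\mf u_\nu].
\end{equation}
Put $W=\bigoplus_{\nu\in\N^m}W_\nu$, and write $\nu^+$ for the decreasing rearrangement of $\nu$.

\begin{lem}\label{lem-weights}\hfill
\begin{enumerate}
\item $W_\nu$ is $t$-exact and depends only on the restriction to $N_n^{\le m}$.
\item $W_\nu F=0$ unless $F$ has a nonzero stalk on some $\mathcal O_\mu$ with $\mu\unrhd\nu^+$.
\item If $\lambda$ has at most $m$ parts and $F$ vanishes on $\mathcal O_\mu$ for all $\mu\rhd\lambda$, then $W_\lambda F\cong F_{x_\lambda}[d_\lambda]$.
\end{enumerate}
In particular, $W$ kills no nonzero object of $D(N_n^{\le m}/G_n)$.
\end{lem}

\begin{proof}
Exactness follows from Corollary~\ref{cor-res}, since $x_\nu$ lies in the open orbit. A point of $x_\nu+\mf u_\nu$ is an iterated extension of $m$ cyclic modules. It therefore has at most $m$ Jordan blocks, and its type dominates $\nu^+$. This proves (1) and (2).

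An extension of finite dimensional modules splits if its middle term is isomorphic to the sum of the outer terms, as one sees by comparing dimensions of Hom spaces. So the points of type $\lambda$ in $x_\lambda+\mf u_\lambda$ form the $U$-orbit of $x_\lambda$. This orbit is an affine space of codimension $\sum_{i<j}\min(\lambda_i,\lambda_j)=d_\lambda$. Now (3) follows from \eqref{eq-W}. For the last claim, apply (3) to a maximal $\lambda$ on which the object is nonzero.
\end{proof}

For $n>0$ let $j$ be the inclusion of the regular orbit, and let $\rho$ be the local system on it given by the regular representation of $\Z/2$. Set $\mathbf P_n=j_!\rho$ and $\mathbf I_n=j_*\rho$, and let $\mathbf P_0=\mathbf I_0$ be the unit object. Write
\[
\mathbf P_\nu=\mathbf P_{\nu_1}*\dots*\mathbf P_{\nu_m},\qquad \mathbf I_\nu=\mathbf I_{\nu_1}*\dots*\mathbf I_{\nu_m}.
\]
By adjunction and Corollary~\ref{cor-res},
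\begin{equation}\label{eq-rep}
R\Hom(F,\mathbf I_\nu)\cong(W_\nu F)^*,\qquad R\Hom(\mathbf P_{\bar\nu},F)\cong W_\nu F .
\end{equation}
The same formulas hold on the open set $N_n^{\le m}$, by Lemma~\ref{lem-weights}(1).

\begin{prop}\label{prop-inj}
The sheaves $\mathbf P_\nu$ and $\mathbf I_\nu$ are perverse. If $\nu$ has sum $n$ and $\ell$ nonzero entries, then $\dim W_\nu\mathbf I_n=2^\ell$.
\end{prop}

\begin{proof}
By \eqref{eq-rep}, $W_\nu\mathbf I_n=R\Hom(\mathbf P_{\bar\nu},\mathbf I_n)=\omega(\mathbf P_{\bar\nu})^*$. By \eqref{eq-omega} this is a vector space of dimension $2^\ell$ in degree zero. Taking $m\ge n$, Lemma~\ref{lem-weights} shows that $\mathbf I_n$ is perverse. So is its Verdier dual $\mathbf P_n$. Now apply Lemma~\ref{lem-ind}.
\end{proof}

\subsection{Fusion on the real line}

The diagonals $s_i=s_j$ divide $\R^r$ into open chambers. Call a sheaf $\cF$ with parameter space $\R^r$ \emph{continuous} if, for every chamber $C$ with inclusion $j\colon C\to\overline C$, the map
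\[
\cF|_{\overline C}\to j_*(\cF|_C)
\]
is an isomorphism. An isomorphism between two continuous sheaves over $C$ extends uniquely to $\overline C$. In particular it specializes to an isomorphism at $s=0$.

\begin{lem}\label{lem-cont}
Induction and restriction preserve continuity and commute with specialization to $s=0$.
\end{lem}

\begin{proof}
Both commute with restriction to locally closed subsets of $\R^r$, by base change. Induction commutes with $j_*$ because $q$ is smooth. The functor $\Res'$ commutes with $j_*$ by \eqref{eq-res}, and hence so does $\Res$, by Corollary~\ref{cor-res}.
\end{proof}

Given sheaves $F_1,\dots,F_r$ on nilpotent cones, translate $F_i$ by the scalar matrix $s_i$. The external product of the translates is continuous, since it is constant in $s$ after a change of coordinates. Inducing gives a continuous family $\cF(F_1,\dots,F_r)$ whose fiber at $s=0$ is $F_1*\dots*F_r$.

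Over a chamber, a module with spectrum in $\{s_1,\dots,s_r\}$ is the direct sum of its generalized eigenspaces, and so is each of its submodules. This has two consequences.

First, over a chamber the family does not depend on the order of the factors. Thus $\cF(F_1,F_2)\cong\cF(F_2,F_1)$ over $s_1<s_2$, where $s_i$ is still attached to $F_i$. Specializing gives a natural isomorphism
\[
\sigma\colon F_1*F_2\to F_2*F_1 .
\]
The second consequence is the following.

\begin{prop}\label{prop-monoidal}
The functor $W$ is monoidal:
\[
W_\nu(F_1*F_2)\cong\bigoplus_{\nu'+\nu''=\nu}W_{\nu'}F_1\otimes W_{\nu''}F_2 .
\]
These isomorphisms respect the action of $(\Z/2)^m$ by the signs of the $m$ blocks.
\end{prop}

\begin{proof}
Over $s_1<s_2$, the diagram defining $\Res_\nu$ on modules with spectrum in $\{s_1,s_2\}$ is the product of the diagrams for the two eigenvalues. Hence, over this chamber, $\Res_\nu\cF(F_1,F_2)$ is the sum over $\nu'+\nu''=\nu$ of the families obtained from $\Res_{\nu'}F_1$ and $\Res_{\nu''}F_2$ by translating and inducing in each of the $m$ blocks.

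Both sides are continuous by Lemma~\ref{lem-cont}. Specialize to $s=0$, take the stalk at $x_\nu$, and use \eqref{eq-omega} in each block.

For three factors, the two resulting isomorphisms are both specializations of the single isomorphism over $s_1<s_2<s_3$, taken through the two walls of that chamber. They agree by uniqueness of the extension to its closure.
\end{proof}

\section{Identification of the category of perverse sheaves}

\subsection{Reminders on quantum matrices}

Let $E=\kk^m$ have basis $v_1,\dots,v_m$. Define $T\in\End(E\otimes E)$ by
\begin{equation}\label{eq-T}
\begin{aligned}
T(v_i\otimes v_i)&=v_i\otimes v_i,\\
T(v_i\otimes v_j)&=-v_j\otimes v_i &&(i<j),\\
T(v_j\otimes v_i)&=v_i\otimes v_j+2\,v_j\otimes v_i &&(i<j).
\end{aligned}
\end{equation}
This operator defines the usual action of $\Ho$ on $E^{\otimes n}$. The quotient of the tensor algebra of $E$ by the image of $T-1$ is the ring of skew polynomials.

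Suppose a bialgebra coacts on $E$ by $v_a\mapsto\sum_i v_i\otimes x_{ia}$. Comparing coefficients shows that $T$ is a comodule map exactly when the relations \eqref{eq-O} hold. The dual of the degree $n$ part of $O$ is therefore the $q$-Schur algebra $\End_{\Ho}(E^{\otimes n})$; see \cite{DD}.

It follows directly from \eqref{eq-O} that each $x_{ia}^2$ is central and that $\Delta(x_{ia}^2)=\sum_jx_{ij}^2\otimes x_{ja}^2$. So $A$ is a bialgebra, and $z$ is central and grouplike. The relations also allow any monomial to be put in lexicographic order. Hence $A$ is spanned by the ordered monomials
\begin{equation}\label{eq-span}
\prod x_{ia}^{p_{ia}}\prod y_{ia}^{\epsilon_{ia}},\qquad p_{ia}\in\N,\quad\epsilon_{ia}\in\{0,1\}.
\end{equation}
Their generating function by degree is $\bigl(\frac{1+t}{1-t}\bigr)^{m^2}$.

\subsection{The geometric Hecke operator}

The stack $N_1/G_1$ has two simple sheaves $V^0$ and $V^1$, where $-1$ acts on $V^\alpha$ by $(-1)^\alpha$. Fix a basis vector in each stalk, and let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $\Z^m$. The space $W_{\varepsilon_i}V^\alpha$ is the stalk of $V^\alpha$, so $W(V^\alpha)$ acquires a basis $v_1^\alpha,\dots,v_m^\alpha$.

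By Proposition~\ref{prop-monoidal}, $W$ is a monoidal functor to vector spaces graded by $\Z^m\times(\Z/2)^m$. The first component records the weight, and the second records the character of the block signs. The degree of $v_i^\alpha$ is $(\varepsilon_i,\alpha\varepsilon_i)$.

\begin{lem}\label{lem-rank2}\hfill
\begin{enumerate}
\item $\sigma(v_i^\alpha\otimes v_i^\beta)=(-1)^\alpha\,v_i^\beta\otimes v_i^\alpha$.
\item On $V^\alpha*V^\alpha$ we have $(\sigma-(-1)^\alpha)^2=0$.
\item If $\alpha\neq\beta$, then $\sigma^2=-1$ on $V^\alpha*V^\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The functor $W_{2\varepsilon_i}$ is $\omega$. Restrict the two families to the modules $\R[t]/\bigl((t-s_1)(t-s_2)\bigr)$. The family $\cF(V^\alpha,V^\beta)$ is trivialized by the generator $t-s_2$ of the submodule with eigenvalue $s_1$ and the generator $1$ of the quotient. The other family is trivialized by $t-s_1$ and $1$. At $s=0$ these are the trivializations \eqref{eq-omega}.

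For $s_1\ne s_2$ we have
\[
1=\frac{t-s_2}{s_1-s_2}+\frac{t-s_1}{s_2-s_1}.
\]
When $s_1<s_2$, the two generators of the $s_1$-eigenline thus differ by a negative scalar, and those of the $s_2$-eigenline by a positive scalar. This gives the sign $(-1)^\alpha$.

(2) The sheaf $F=V^\alpha*V^\alpha$ is the direct image, under $T^*\R P^1\to N_2$, of a local system that is trivial once equivariance is forgotten. By (1), the image $Q$ of $\sigma-(-1)^\alpha$ is supported at the origin. Let $i$ be the inclusion of the origin. The composite $Q\hookrightarrow F\twoheadrightarrow Q$ factors through the natural map $H^1(i^!F)\to H^1(i^*F)$. This map is multiplication by the Euler class of $T^*\R P^1$, which is zero.

(3) The local system is now nontrivial on the zero section $\R P^1$. Since $2$ is invertible, $V^\alpha*V^\beta$ has zero stalk at the origin. Its endomorphisms are therefore determined on the regular orbit, where (1) applies.
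\end{proof}

\begin{lem}\label{lem-R}
For $i<j$,
\begin{align*}
\sigma(v_i^\alpha\otimes v_j^\beta)&=-v_j^\beta\otimes v_i^\alpha,\\
\sigma(v_j^\alpha\otimes v_i^\beta)&=v_i^\beta\otimes v_j^\alpha+2(-1)^\alpha\delta_{\alpha\beta}\,v_j^\beta\otimes v_i^\alpha .
\end{align*}
\end{lem}

\begin{proof}
The weight space in question is $\Res_{(1,1)}$. Consider the counit of adjunction from $\Res_{(1,1)}\cF(V^\beta,V^\alpha)$ to the translate of $V^\beta\boxtimes V^\alpha$. It is defined over all of $\R^2$. Over either chamber, it is the projection onto the summand in which $V^\beta$ occupies the first block. So the coefficient of $v_i^\beta\otimes v_j^\alpha$ in an element of $W(V^\beta*V^\alpha)$ can be computed using either chamber.

Over the chamber that defines $\sigma$, the two families and their decompositions are identified. Hence the coefficient of $v_i^\beta\otimes v_j^\alpha$ in $\sigma(w)$ equals the coefficient of $v_j^\alpha\otimes v_i^\beta$ in $w$. Thus there are scalars $c,c'$, depending on $\alpha$ and $\beta$, with
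\[
\sigma(v_i^\alpha\otimes v_j^\beta)=c\,v_j^\beta\otimes v_i^\alpha,\qquad
\sigma(v_j^\alpha\otimes v_i^\beta)=v_i^\beta\otimes v_j^\alpha+c'\,v_j^\beta\otimes v_i^\alpha .
\]
If $\alpha=\beta$, Lemma~\ref{lem-rank2}(2) determines the trace and determinant of this matrix. It gives $c'=2(-1)^\alpha$ and $c=-1$. If $\alpha\ne\beta$, then $c'=0$ because $\sigma$ preserves the $(\Z/2)^m$-grading, and $c=-1$ by Lemma~\ref{lem-rank2}(3).
\end{proof}

From now on we modify the monoidal structure of $W$ by the bicharacter
\[
b\bigl((\nu,\tau),(\nu',\tau')\bigr)=(-1)^{\sum_{i<j}\nu_i\tau'_j}
\]
of $\Z^m\times(\Z/2)^m$. For $i<j$ this multiplies $v_i^\alpha\otimes v_j^\beta$ by $(-1)^\beta$, and it fixes the other basis vectors. Lemmas~\ref{lem-rank2}(1) and \ref{lem-R} then become the following.

\begin{prop}\label{prop-R}
Identify $W(V^0)$ and $W(V^1)$ with $E$. On $W(V^\alpha*V^\beta)=E\otimes E$, the map $(-1)^\alpha\sigma$ is $T$ if $\alpha=\beta$, and is the transposition of the factors if $\alpha\ne\beta$. \qed
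\end{prop}

\subsection{The size of the bialgebra}

Let $\cP_m=\bigoplus_n\Perv(N_n^{\le m}/G_n)$. If a module has at most $m$ Jordan blocks, so do its submodules and quotients. Thus $*$ descends to $\cP_m$.

The functor $W$ is exact, faithful and monoidal on $\cP_m$. By Tannakian reconstruction \cite[Section 5.4]{EGNO}, it induces a monoidal equivalence
\[
\cP_m\simeq B\comod
\]
for a graded bialgebra $B$, whose graded dual is $\End(W)$. By \eqref{eq-rep}, the regular comodule $B$ corresponds to $\bigoplus_{\nu\in\N^m}\mathbf I_\nu$.

\begin{prop}\label{prop-size}
The Hilbert series of $B$ is $\bigl(\frac{1+t}{1-t}\bigr)^{m^2}$.
\end{prop}

\begin{proof}
Proposition~\ref{prop-inj} gives
\[
\sum_n\dim W(\mathbf I_n)\,t^n=(1+2t+2t^2+\cdots)^m=\Bigl(\frac{1+t}{1-t}\Bigr)^m .
\]
Since $W$ is monoidal, $B\cong\bigl(\bigoplus_nW(\mathbf I_n)\bigr)^{\otimes m}$ as a graded vector space.
\end{proof}

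\begin{prop}\label{prop-gen}
The algebra $B$ is generated by the matrix coefficients of $V=V^0\oplus V^1$.
\end{prop}

\begin{proof}
It suffices to show that each $\mathbf I_n$ is a quotient of $V^{*n}$. For then the regular comodule is a quotient of a sum of tensor powers of $V$.

Let $\xi\in\omega(V)^*$ take the value $1$ on both basis vectors. The functional $\xi^{\otimes n}$ on $\omega(V^{*n})$ defines a morphism $V^{*n}\to\mathbf I_n$. By \eqref{eq-rep} and the faithfulness of $W$, it is enough to show that
\[
\Hom(\mathbf P_\nu,V^{*n})\to\Hom(\mathbf P_\nu,\mathbf I_n)=\bigotimes_i\omega(\mathbf P_{\nu_i})^*
\]
is surjective for every $\nu$.

This map sends a product $f_1*\dots*f_m$ of morphisms $f_i\colon\mathbf P_{\nu_i}\to V^{*\nu_i}$ to $\bigotimes_i\xi^{\otimes\nu_i}\circ\omega(f_i)$. For $\nu_i>0$, the map $\omega(f_i)$ is an arbitrary $\Z/2$-equivariant map from the regular representation to $\omega(V)^{\otimes\nu_i}$. The functional $\xi^{\otimes\nu_i}$ is nonzero on both isotypic components of the target. So the functionals $\xi^{\otimes\nu_i}\circ\omega(f_i)$ span $\omega(\mathbf P_{\nu_i})^*$.
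\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm-main}
There is a monoidal equivalence $\cP_m\simeq A\comod$. It sends $V^0$ and $V^1$ to the natural comodules of the two copies of $O$, and it sends $W_\nu$ to the $\nu$-weight space. Moreover,
\[
\bigoplus_nD(N_n^{\le m}/G_n)\simeq D^b(A\comod).
\]
\end{thm}

\begin{proof}
Let $x_{ia},y_{ia}\in B$ be the matrix coefficients of $V^0$ and $V^1$. The morphisms $\sigma$ become comodule maps. By Proposition~\ref{prop-R}, both matrices therefore satisfy \eqref{eq-O}, and the entries of one commute with the entries of the other.

Next we show that $x_{ia}^2=y_{ia}^2$. These elements are the matrix coefficients of $V^0*V^0$ and of $V^1*V^1$ from $v_a\otimes v_a$ to $v_i\otimes v_i$. We must check that they take the same value on every natural transformation $W_{2\varepsilon_a}\to W_{2\varepsilon_i}$. Both of these functors equal $\omega$. Under this identification $v_a\otimes v_a$ and $v_i\otimes v_i$ are the same vector. The functor $\omega$ is represented by $\mathbf P_2$, so its endomorphism algebra is $\kk[\Z/2]$. The group $\Z/2$ acts trivially on both $\omega(V^0*V^0)$ and $\omega(V^1*V^1)$. Hence $x_{ia}^2=y_{ia}^2$.

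We obtain a map of graded bialgebras $A\to B$. It is surjective by Proposition~\ref{prop-gen}. It is then bijective by \eqref{eq-span} and Proposition~\ref{prop-size}. The two weight gradings are monoidal and agree on $V$, so they agree on all objects.

For the derived statement we use the following criterion \cite[Proposition 3.1.16]{BBD}. The realization functor from the bounded derived category of the heart is an equivalence if every morphism $F\to F'[i]$, with $F,F'$ in the heart and $i>0$, is killed by some monomorphism $F'\to F''$. Every $F'$ embeds in a finite sum of objects $\mathbf I_\nu$. By \eqref{eq-rep} and the $t$-exactness of $W_\nu$, we have $\Hom(F,\mathbf I_\nu[i])=0$ for $i\ne0$. So the criterion applies.
\end{proof}

The proof also shows that the monomials \eqref{eq-span} are a basis of $A$. In particular, the first copy of $O$ embeds in $A$, and $z$ is not a zero divisor.

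\section{The real affine Grassmannian}

Let $\Gr$ be the space of $\R[[t]]$-lattices in $\R((t))^m$. Put $\Lambda_0=\R[[t]]^m$ and $K=GL_m(\R[[t]])$. The $K$-orbits are indexed by weakly decreasing $\lambda\in\Z^m$. The orbit of the lattice $\bigoplus_it^{-\lambda_i}\R[[t]]$ has dimension $(m-1)|\lambda|-2d_\lambda$, where $|\lambda|=\sum_i\lambda_i$.

We consider equivariant sheaves supported on finitely many orbits, and define perversity by the bounds $d_\lambda$ as before. For fixed $|\lambda|$ this is the middle perversity up to a shift. Convolution is defined in the usual way, without a shift.

Let $\Gr^+$ consist of the lattices containing $\Lambda_0$, and $\Gr^{++}$ of those containing $t^{-1}\Lambda_0$. Sending $\Lambda$ to the module $\Lambda/\Lambda_0$ defines a map of stacks
\[
\kappa\colon\Gr^+/K\to\bigsqcup_nN_n^{\le m}/G_n .
\]

\begin{lem}\label{lem-kappa}
The functor $\kappa^*$ is $t$-exact and monoidal. It restricts to an equivalence between complexes supported on the matrices with exactly $m$ Jordan blocks and $K$-equivariant complexes supported on $\Gr^{++}$.
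\end{lem}

\begin{proof}
Let $Y_n$ be the space of pairs $(x,f)$, where $x\in N_n$ and $f\colon\R^n\to\R^m$ is linear and injective on $\ker x$. The formula
\[
u\mapsto\sum_{i\ge0}f(x^iu)\,t^{-i-1}
\]
identifies such $f$ with embeddings of the module $(\R^n,x)$ into $\R((t))^m/\Lambda_0$. So $Y_n$ is a principal $G_n$-bundle over the part of $\Gr^+$ with $|\lambda|=n$. The map $\kappa$ is induced by the projection $Y_n\to N_n^{\le m}$. This projection is smooth and preserves the labels of orbits, so $\kappa^*$ is $t$-exact.

Lattices between $\Lambda_0$ and $\Lambda$ correspond to submodules of $\Lambda/\Lambda_0$. So $\kappa^*$ is monoidal, by proper base change.

The matrices with exactly $m$ blocks form a closed subset of $N_n^{\le m}$ whose preimage is the corresponding part of $\Gr^{++}$. Over this subset, $f\mapsto f|_{\ker x}$ makes $Y_n$ an affine bundle over the principal $GL_m(\R)$-bundle of isomorphisms $\ker x\to\R^m$. This map is equivariant for $K\to GL_m(\R)$, whose kernel is prounipotent. Hence $\kappa^*$ is fully faithful there. It induces a bijection on orbits and on their equivariant local systems, so it is also essentially surjective.
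\end{proof}

\begin{thm}\label{thm-satake}
There is a monoidal equivalence $\Perv(\Gr/K)\simeq A[z^{-1}]\comod$, and $D(\Gr/K)\simeq D^b(A[z^{-1}]\comod)$.
\end{thm}

\begin{proof}
Composing Theorem~\ref{thm-main} with $\kappa^*$ gives an exact monoidal functor $\Phi$ from $A\comod$ to perverse sheaves on $\Gr$.

The one dimensional comodule $\kk z$ has the single weight $(2^m)$. By Lemma~\ref{lem-weights}(3), it corresponds to a simple perverse sheaf supported on the orbit of type $(2^m)$, which is closed in $N_{2m}^{\le m}$. Hence $\Phi(\kk z)$ is a skyscraper of rank one at $t^{-2}\Lambda_0$. Convolution with it is translation by $t^{-2}$, up to a character of $K$ and a shift. This is a $t$-exact autoequivalence.

The element $z$ is central, grouplike and not a zero divisor. So $A[z^{-1}]\comod$ is obtained from $A\comod$ by inverting the central object $\kk z$. The functor $\Phi$ therefore extends to a monoidal functor with
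\[
\Phi(z^{-r}\otimes M)=\Phi(\kk z)^{-r}*\Phi(M).
\]
For $r\ge1$, the comodule $z^r\otimes M$ corresponds to a sheaf supported on the matrices with exactly $m$ blocks. Conversely, a large enough translation moves the support of any sheaf on $\Gr$ into $\Gr^{++}$. By Lemma~\ref{lem-kappa}, the extended functor is fully faithful and essentially surjective onto $\Perv(\Gr/K)$.

Finally, take a morphism $F\to F'[i]$ between perverse sheaves on $\Gr$, with $i>0$. After translation it is the pullback under $\kappa$ of a morphism on $N_n^{\le m}$. That morphism is killed by a monomorphism, as in the proof of Theorem~\ref{thm-main}. Since $\kappa^*$ is $t$-exact, the same holds on $\Gr$, and the criterion of \cite{BBD} applies again.
\end{proof}

For example, taking self-extensions of the unit object gives
\[
\mathrm{Ext}^*_{A[z^{-1}]}(\kk,\kk)\cong H^*(BO(m),\kk),
\]
the polynomial ring on the Pontryagin classes.

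\section{Identification of the cohomology of real Springer varieties}

Fix $m\ge n$, so that $N_n^{\le m}=N_n$. Theorem~\ref{thm-main} identifies $D(N_n/G_n)$ with the bounded derived category of finite dimensional $\mf S$-modules, and $W_\nu$ with multiplication by $e_\nu$.

The real Springer sheaf $(V^0)^{*n}$ has stalk $R\Gamma(X^\lambda_\R,\kk)$ at $x_\lambda$, and it corresponds to $M=E^{\otimes n}$. By Proposition~\ref{prop-R}, the morphisms $\sigma$ on adjacent factors correspond to the operators \eqref{eq-T}. They therefore define an action of $\Ho$ on the Springer sheaf, and hence on $H^*(X^\lambda_\R,\kk)$.

Recall that $e=\sum e_\nu$, summed over the $\nu$ for which $\nu^+\unlhd\lambda$ fails.

\begin{thm}\label{thm-springer}
For every $i$ there is an isomorphism of $\Ho$-modules
\[
H^{d_\lambda-i}(X^\lambda_\R,\kk)\cong H^{-i}\,\mathrm{Cone}\Bigl(e_\lambda\mf Se\overset{L}{\otimes}_{e\mf Se}eM\to e_\lambda M\Bigr).
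\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem-weights}, a complex is supported on $\overline{\mathcal O}_\lambda$ exactly when its cohomology modules are killed by $e$. Let $\iota$ be the inclusion of $\overline{\mathcal O}_\lambda$ and $j$ the inclusion of its complement. For a perverse sheaf $F$, consider the triangle
\[
j_!j^*F\to F\to\iota_*\iota^*F\to .
\]
Let $Q$ be the complex of $\mf S$-modules corresponding to $j_!j^*F$. It has no nonzero maps to shifts of simple modules killed by $e$. So every term of its minimal projective resolution is a sum of summands of $\mf Se$. Hence
\[
\mf Se\overset{L}{\otimes}_{e\mf Se}eQ\to Q
\]
is an isomorphism. Moreover $eQ\cong eF$, because $e$ kills the cohomology of the third term of the triangle.

Now apply $W_\lambda=e_\lambda$ to the triangle. By Lemma~\ref{lem-weights}(3), the third term becomes $F_{x_\lambda}[d_\lambda]$. All these identifications are natural in $F$. Taking $F$ to be the Springer sheaf proves the theorem.
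\end{proof}

The cone in Theorem~\ref{thm-springer} is computed by the bar complex displayed in the introduction. Its degree zero homology has a familiar description.

\begin{cor}\label{cor-specht}
$H^{d_\lambda}(X^\lambda_\R,\kk)$ is isomorphic to the Specht module $S^\lambda_{-1}$.
\end{cor}

\begin{proof}
The weight space $e_\nu M$ is the permutation module $M^\nu$ of $\Ho$. The algebra $\mf S$ acts on $M$ through its surjection onto the $q$-Schur algebra. By Theorem~\ref{thm-springer}, the top cohomology is the quotient of $M^\lambda$ by the images of all homomorphisms $M^\nu\to M^\lambda$ for which $\nu^+\unlhd\lambda$ fails.

We use the semistandard basis theorem \cite[Chapter 4]{Mat}. The module $M^\lambda$ has a basis indexed by pairs of tableaux of shapes $\mu\unrhd\lambda$. The Specht module is the quotient by the span $M^{\rhd\lambda}$ of the basis elements with $\mu\rhd\lambda$. The space $\Hom(M^\nu,M^\lambda)$ has a basis indexed by pairs of tableaux of shapes $\mu$ dominating both $\lambda$ and $\nu^+$. The image of such a basis map lies in the span of the basis elements of shapes $\unrhd\mu$.

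If $\nu^+\unlhd\lambda$ fails, then $\mu\neq\lambda$, so the image lies in $M^{\rhd\lambda}$. Conversely, each basis element of shape $\mu\rhd\lambda$ lies in the image of a homomorphism $M^\mu\to M^\lambda$. The quotient is therefore $M^\lambda/M^{\rhd\lambda}=S^\lambda_{-1}$.
\end{proof}

\begin{example}
Take $n=m=2$ and $\lambda=(1,1)$, so that $X^\lambda_\R=\R P^1$. The idempotents $e_{(2,0)}$ and $e_{(0,2)}$ are equivalent, so we may replace $e$ by the first. Then $e\mf Se=\kk[\Z/2]$, and $eM$ is its trivial module. The cone in Theorem~\ref{thm-springer} is that of a map $\kk^2\to\kk^2$ of rank one. Its cokernel is $H^1(\R P^1)$, and its kernel is $H^0(\R P^1)$. One of the two dimensions of the source is spanned by a functional dual to a monomial in the $y_{ia}$. So the second copy of $O$ acts trivially on the Springer sheaf but is needed to see the cohomology below the top degree.
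\end{example}

\end{document}
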